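\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\bS{{\mathbb S}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\cF{{\mathcal F}}
\newcommand\cX{{\mathcal X}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cV{{\mathcal V}}
\newcommand\mass{{\mathbf M}}
\newcommand\p{{\mathbf p}}
\newcommand\eps{\varepsilon}
\newcommand\supp{{\rm spt}}
\newcommand\Sing{{\rm Sing}}
\newcommand\res{\mathbin{\llcorner}}
\newcommand\cur[1]{\llbracket #1\rrbracket}

\title[Singularities of min-max varifolds]{Almgren's dimension bound fails\\ for min-max varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
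\subjclass[2020]{49Q15, 49Q20, 53C42}
\keywords{Min-max theory, Regularity, Higher codimension}

\begin{document}

\begin{abstract}
In every dimension $m\geq 2$ and every codimension at least two we construct a smooth metric on the sphere whose min-max varifold has a singular set of dimension $m-1$. The singular set can in fact be any nonempty closed subset of an $(m-1)$-sphere. This disproves the conjecture that the varifolds produced by the Almgren--Pitts theory are as regular as area minimizing currents. For $m=2$, no branched minimal surface with isolated singularities has area equal to the width of our metric, if the prescribed set is infinite.
\end{abstract}

\maketitle

\section{Introduction}

Almgren developed two ways of producing $m$-dimensional minimal varieties in a Riemannian manifold. The first is to minimize mass among integral currents. The minimizers are smooth embedded submanifolds outside a closed set of dimension at most $m-2$: this is the theorem of \cite{Alm}, proved anew by De Lellis and Spadaro \cite{DS} through their center manifold. For $m=2$ the singular points are isolated and the minimizer is a branched minimal surface \cite{Chang,DSS}.

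The second way is min-max over families of cycles \cite{Alm62,Alm65,Pitts}, which gives a stationary integral varifold in every dimension and codimension. For hypersurfaces, Pitts \cite{Pitts} and Schoen and Simon \cite{SS} proved that this varifold has the same regularity as a minimizer. It has been conjectured that this remains true in higher codimension, so that the singular set of a min-max varifold should have dimension at most $m-2$ (see the introduction of \cite{CZ} for a recent formulation).

We show that the conjecture is false for all $m\geq 2$, in every codimension larger than one. The counterexample concerns the basic min-max problem, that of sweeping out a sphere. The min-max varifold is an immersed minimal $m$-sphere which crosses itself along a prescribed closed subset of an $(m-1)$-dimensional submanifold. It appears in every minimizing sequence of sweepouts, and for one optimal sweepout it is the only critical varifold. The precise statement is Theorem \ref{t:main}. We now describe the main points of the proof.

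\subsection{Skew sheets}
Consider in $\R^{m-1}\times\R^3$ the two planes
\[
\{\xi_2=0,\ \xi_3=t\}\qquad\text{and}\qquad\{\xi_1=0,\ \xi_3=-t\}\,.
\]
For $t=0$ they cross along an $(m-1)$-plane, and one saves area by cutting and reconnecting them. It would seem that a sweepout can always use this saving to avoid the crossing. For $t\neq0$, however, the planes are disjoint, and before saving any area one must spend some to join them. There is thus a barrier of positive height around each pair with $t\neq 0$, although the height tends to zero with $t$. Nothing of this kind happens for hypersurfaces, where two disjoint sheets cannot converge smoothly to a transversal crossing.

\subsection{Barriers against slopes}
We build a sweepout by immersed spheres $\Sigma_p$ and a segment of parameters, ending at $p=0$, along which two pieces of $\Sigma_p$ approach each other as above. For a first metric the spheres near this segment are locally calibrated and all have the same area. We then lower the area of every sphere but $\Sigma_0$, by amounts much smaller than the barriers. A nearly optimal sweepout which passes by one end of the segment is then unable to cross the barriers before it comes close to $\Sigma_0$. The formal argument follows a local degree along the segment, and needs no estimate on the height of the barriers.

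\subsection{Earlier work}
For stationary integral varifolds in Euclidean space the singular set has dimension at most $m-1$ by \cite{OAI}. Our examples attain this dimension within the class of min-max varifolds, in a Riemannian ambient. For surfaces, branched minimal immersions are obtained by other min-max schemes, in which the genus is controlled (see \cite{Riv,PR,CZ}).

Several of our tools are known. Simon \cite{Simon} and Liu \cite{Liu} prescribe singular sets of stable hypersurfaces and of minimizing currents by choosing a smooth metric, and from them we take the use of a function with prescribed zero set. Adapting a metric to a foliation goes back to Sullivan \cite{Sul}. Proposition \ref{p:barrier} is a version of the local minimality theorems of Federer \cite{Fed75} and White \cite{W94}. Section \ref{s:sard} uses the finite dimensional reduction of White \cite{W91}.

\subsection{What is not proved}
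The varifold we construct is smooth as an immersion, and our metrics are not generic (cf.~\cite{W19}). Two weaker forms of the conjecture therefore remain open: that the bound $m-2$ holds for generic metrics, and that it holds for the set where the varifold is not immersed. Moreover, for $m\geq3$ we exclude that the width equals the area of another smooth minimal submanifold, but we do not exclude that it equals the mass of another singular stationary varifold.

\section{Main theorem and scheme of the construction}

In this section we state the main theorem and the three propositions on which it rests. The propositions are proved in Sections \ref{s:leaves}--\ref{s:degree}.

\subsection{Sweepouts}
Fix $m\geq2$ and $k\geq 2$, set $n=m+k$ and let
\[
\bS:=\{(x,p)\in\R^{m+1}\times\R^k:|x|^2+|p|^2=100\}\,.
\]
We write $\p:\bS\to\R^k$ for the second projection and $B_r(p)$, $B_r=B_r(0)$ for open balls in $\R^k$. We identify $\{|\p|<10\}$ with $S^m\times B_{10}$ through $(x,p)\mapsto(x/|x|,p)$, and set $S_p:=\cur{S^m\times\{p\}}$.

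The space of integral $m$-cycles in $\bS$ is denoted by $\cZ$. It is endowed with the flat norm $\cF$ of the round metric. The mass with respect to a metric $g$ is $\mass_g$, and $|T|$ is the varifold of $T$. We use two results of Almgren \cite{Alm62}.
\begin{itemize}
\item[(A1)] $\pi_k(\cZ)\cong\Z$. A generator is $p\mapsto S_p$, regarded as a map on $\bar B_{10}/\partial B_{10}=S^k$.
\item[(A2)] There is $\delta_0>0$ such that two continuous maps $\Phi,\Phi':S^k\to\cZ$ with bounded masses and $\sup\cF(\Phi-\Phi')<\delta_0$ are homotopic.
\end{itemize}

\begin{definition}
A \emph{sweepout} is a continuous map $\Phi:S^k\to\cZ$ which has bounded mass and is not null-homotopic. The \emph{width} of a metric $g$ is
\[
W(g):=\inf_\Phi\,\sup_{z\in S^k}\mass_g(\Phi(z))\,.
\]
A sequence of sweepouts $\Phi_j$ is \emph{minimizing} if $\sup\mass_g(\Phi_j)\to W(g)$. Its \emph{critical set} consists of the varifolds of mass $W(g)$ which are subsequential limits of varifolds $|\Phi_j(z_j)|$.
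\end{definition}

The Almgren--Pitts theory finds its stationary varifold in the critical set of a minimizing sequence. As usual, $\Sing\,V$ is the set of points of $\supp\,V$ near which $V$ is not an integer multiple of a smooth embedded submanifold.

\begin{theorem}[Singular min-max varifolds]\label{t:main}
Let $K\subset S^{m-1}$ be closed and nonempty. There are a smooth metric $g$ on $\bS$ and a minimal immersion $\iota:S^m\to(\bS,g)$ of area $W(g)$, whose varifold $V$ has the following properties.
\begin{itemize}
\item[(i)] $\Sing\,V$ is the image of $K$ under a smooth embedding $S^{m-1}\to\bS$. At each singular point the tangent cone consists of two $m$-planes meeting orthogonally along an $(m-1)$-plane.
\item[(ii)] There is a sweepout $\Phi_0$, generating $\pi_k(\cZ)$ and continuous also in the varifold topology, such that the constant sequence $\Phi_0$ is minimizing and has critical set $\{V\}$.
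\item[(iii)] $V$ belongs to the critical set of every minimizing sequence.
\item[(iv)] Every minimal immersion of a closed $m$-manifold into $(\bS,g)$ with area $W(g)$ is a reparametrization of $\iota$. If $m=2$, the same holds for branched minimal immersions of closed Riemann surfaces.
\end{itemize}
\end{theorem}

In (iv) the domain may be disconnected, so that integer multiplicities are included. The choice $K=S^{m-1}$ gives a singular set of dimension $m-1$. Other choices give any dimension between $0$ and $m-1$, or Cantor sets of positive $\mathcal H^{m-1}$ measure.

\subsection{The leaves}
Let $U\subset\R^k$ be open. We call the submanifolds $S^m\times\{p\}$ of $S^m\times U$ \emph{leaves}.

\begin{definition}
Let $\omega$ be a volume form on $S^m$, and let $\pi:S^m\times U\to S^m$ be a smooth map which restricts to an orientation preserving diffeomorphism on each leaf. A metric on $S^m\times U$ is \emph{adapted} to $(\pi,\omega)$ if the fibers of $\pi$ are orthogonal to the leaves and $\pi^*\omega$ restricts to the Riemannian volume form of each leaf.
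\end{definition}

In this situation $\pi^*\omega$ is closed, simple and of unit length. It is thus a calibration, and the only planes it calibrates are those tangent to the leaves. In particular the leaves are minimal and have area $\int\omega$.

We set $p_*:=(-5,0,\dots,0)\in\R^k$ and denote by $\sigma$ the closed segment joining $p_*$ to $0$.

\begin{proposition}[Leaves]\label{p:leaves}
There are a smooth map $E:S^m\times B_{10}\to S^m\times B_{10}\subset\bS$, a smooth metric $g_0$ on $\bS$, a number $w>0$, a nonempty open set $P\subset S^m$ and an open set $U$ with $\sigma\cup\bar B_1(p_*)\subset U\subset B_8$, such that the following holds for $\iota_p:=E(\cdot,p)$ and $\Sigma_p:=(\iota_p)_\sharp\cur{S^m}$.
\begin{itemize}
\item[(a)] $E$ maps $(S^m\setminus\bar P)\times B_2$ into itself, is the identity outside a compact subset of it, and is homotopic to the identity through maps with these properties. Each $\iota_p$ is an immersion and is injective outside a null set.
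\item[(b)] $\iota_p$ is an embedding for $p\in\sigma\setminus\{0\}$, while $|\Sigma_0|$ satisfies Theorem \ref{t:main}(i) for the metric $g_0$.
\item[(c)] $E$ is a local diffeomorphism on $S^m\times U$, and there $E^*g_0$ is adapted to some pair $(\pi,\omega)$ with $\int\omega=w$.
\item[(d)] $\mass_{g_0}(\Sigma_p)\leq w$ for every $p$.
\end{itemize}
\end{proposition}

We set $\Sigma_p:=0$ for $|p|\geq10$. By (a) and (A1), $p\mapsto\Sigma_p$ is a sweepout $\Phi_0$ which generates $\pi_k(\cZ)$ and is continuous in the varifold topology.

\subsection{Barriers and local degree}
Fix an $m$-form $\alpha$ compactly supported in $P$ with $\int\alpha=1$, and $\vartheta\in C^\infty_c(B_{10})$ equal to $1$ on $\bar B_8$. For $T\in\cZ$ define $\tau(T)\in\R^k$ and $d(T)\geq0$ by
\[
\tau_j(T):=T\big(\vartheta(\p)\,\p_j\,\alpha\big)\qquad\text{and}\qquad d(T):=\cF(T-\Sigma_{\tau(T)})\,.
\]
Both maps are continuous on $\cZ$, and $\tau(\Sigma_p)=p$ for $|p|\leq8$.

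\begin{proposition}[Barriers]\label{p:barrier}
Let $I\subset\sigma\setminus\{0\}$ be compact, and let $\hat g$ be a smooth metric which equals $g_0$ near $\bigcup_{p\in I}\supp\,\Sigma_p$. For every sufficiently small $r>0$ the following holds.
\begin{itemize}
\item[(a)] If $\tau(T)\in I$ and $d(T)\leq r$, then $\mass_{\hat g}(T)\geq w$, with equality only if $T=\Sigma_{\tau(T)}$.
\item[(b)] For every $r'>0$ there is $\eta>0$ such that $d(T)<r'$ whenever $\tau(T)\in I$, $d(T)\leq r$ and $\mass_{\hat g}(T)\leq w+\eta$.
\end{itemize}
\end{proposition}

We call such an $r$ \emph{admissible} for $(\hat g,I)$.

Let $\Phi$ be a sweepout, and assume that there is no $z$ with $\tau(\Phi(z))=p$ and $d(\Phi(z))=r$. We then define
\[
\deg(\Phi,p,r):=\deg\big(\tau\circ\Phi,\ \{d\circ\Phi<r\},\ p\big)\,,
\]
the Brouwer degree of $\tau\circ\Phi$ on an open subset of $S^k$. It does not change when $(p,r)$ moves continuously through pairs for which it is defined. If it is nonzero, some $z$ satisfies $\tau(\Phi(z))=p$ and $d(\Phi(z))<r$.

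To force a nonzero degree at $p_*$ we stretch the metric across the leaves. Fix a smooth $\zeta:\R^k\to[0,1]$ which vanishes on $B_2$ and equals $1$ outside $B_3$, and set
\[
g_R:=g_0+R^2\zeta(\p)\,|d\p|^2\,.
\]
Then $g_R\geq g_0$. By Proposition \ref{p:leaves}(a), $g_R=g_0$ near $\supp\,\Sigma_0$ and $\mass_{g_R}(\Sigma_p)=\mass_{g_0}(\Sigma_p)$ for all $p$.

\begin{proposition}[Initial degree]\label{p:degree}
Let $r_0$ be admissible for $(g_0,\{p_*\})$. There are $R>0$ and $\eta_*>0$ with the following property. If $\Phi$ is a sweepout with $\sup\mass_{g_R}(\Phi)\leq w+\eta_*$, then one of the degrees $\deg(\Phi,p_*,r_0)$ and $\deg(-\Phi,p_*,r_0)$ is defined and nonzero.
\end{proposition}

\section{Proof of Theorem \ref{t:main}(i)--(iii)}\label{s:main}

\subsection{The metric}
For $l\geq0$ set $p_l:=2^{-l}p_*$, let $I_l$ be the segment $[p_l,p_{l+1}]$, and let $Y_l$ be the union of the sets $\supp\,\Sigma_p$ with $p\in[p_l,0]$. The compact sets $Y_l$ decrease to $\supp\,\Sigma_0$. For $l\geq1$ choose a smooth $\chi_l:\bS\to[0,1]$ which vanishes near $Y_l$ and is positive at distance more than $1/l$ from $Y_l$. Set
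\[
\hat g_0:=g_0\qquad\text{and}\qquad \hat g_l:=e^{-(\chi_1+\dots+\chi_l)}g_0\,.
\]
Since $\hat g_l=g_0$ near $Y_l$, we can choose radii $r_l\downarrow0$ with $r_l$ admissible for $(\hat g_l,I_l)$. Let $R$ and $\eta_*$ be given by Proposition \ref{p:degree}. By Proposition \ref{p:barrier}(b) there are $\eta_l\in\,]0,\eta_*]$ such that
\begin{equation}\label{e:gap}
\tau(T)\in I_l\ \text{ and }\ r_{l+1}\leq d(T)\leq r_l\quad\Longrightarrow\quad \mass_{\hat g_l}(T)>w+\eta_l\,.
\end{equation}
Next choose $\eps_l\in\,]0,1]$, $l\geq1$, so small that $\eps_l\|\chi_l\|_{C^l}\leq2^{-l}$ and
\begin{equation}\label{e:tail}
\Lambda_l\,w<w+\eta_l\quad\text{for all } l\geq0\,,\qquad\text{where }\ \Lambda_l:=\exp\Big(\frac m2\sum_{j>l}\eps_j\Big)\,.
\end{equation}
The function $\psi:=\sum_l\eps_l\chi_l$ is smooth. It vanishes to infinite order on $\supp\,\Sigma_0$ and is positive elsewhere. We define
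\begin{equation}\label{e:metric}
g=g^s:=e^{-s\psi}g_R\,,\qquad \iota:=\iota_0\,,\qquad V:=|\Sigma_0|\,.
\end{equation}
In this section $s\in\,]0,1]$ is arbitrary. It will be chosen in Section \ref{s:sard}.

The metrics $g$ and $g_0$ agree to infinite order along $\supp\,\Sigma_0$. Hence, by Proposition \ref{p:leaves}, $\iota$ is minimal, has area $w$ and satisfies (i). Observe also that
\begin{equation}\label{e:compare}
\mass_{g_R}\leq\Lambda_0\,\mass_g\qquad\text{and}\qquad\mass_{\hat g_l}\leq\Lambda_l\,\mass_g\quad\text{for all }l\geq 0\,.
\end{equation}

\subsection{The optimal sweepout}
If $0<|p|<10$, the leaf $\Sigma_p$ contains $P\times\{p\}$, where $\psi>0$. Thus $\mass_g(\Sigma_p)<\mass_{g_R}(\Sigma_p)\leq w$. Therefore $W(g)\leq w$, and the continuous function $p\mapsto\mass_g(\Sigma_p)$ attains the value $w$ only at $0$. Property (ii) follows once we know that $W(g)=w$.

\subsection{Following the degree}
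Fix $i\geq1$. By \eqref{e:tail} there is $\bar\eta_i>0$ with $\Lambda_l(w+\bar\eta_i)\leq w+\eta_l$ for all $l<i$. Let $\Phi$ be a sweepout with $\sup\mass_g(\Phi)\leq w+\bar\eta_i$.

By \eqref{e:compare} we can apply Proposition \ref{p:degree}. After replacing $\Phi$ with $-\Phi$ if necessary, $\deg(\Phi,p_0,r_0)\neq0$. For $l<i$, \eqref{e:gap} and \eqref{e:compare} show that $\deg(\Phi,p,r)$ is defined for all $(p,r)\in I_l\times[r_{l+1},r_l]$. Hence
\[
\deg(\Phi,p_i,r_i)=\deg(\Phi,p_{i-1},r_{i-1})=\dots=\deg(\Phi,p_0,r_0)\neq0\,.
\]
So there is $z$ such that $T=\Phi(z)$ has $\tau(T)=p_i$ and $d(T)<r_i$. Proposition \ref{p:barrier}(a) and \eqref{e:compare} give
\begin{equation}\label{e:slice}
\cF(T-\Sigma_{p_i})<r_i\qquad\text{and}\qquad\mass_g(T)\geq w/\Lambda_i\,.
\end{equation}

If $\sup\mass_g(\Phi)\leq w$, this applies for every $i$. Since $\Lambda_i\to1$, we get $\sup\mass_g(\Phi)=w$. Thus $W(g)=w$, and (ii) is proved.

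If $\Phi_j$ is minimizing, \eqref{e:slice} applies to $\Phi_j$ with indices $i(j)\to\infty$. We find points $z_j$ and signs such that $\pm\Phi_j(z_j)\to\Sigma_0$ in the flat norm and $\mass_g(\Phi_j(z_j))\to w=\mass_g(\Sigma_0)$. Convergence of currents together with convergence of their masses implies convergence of the varifolds. So $|\Phi_j(z_j)|\to V$, which is (iii).\qed

\section{Construction of the leaves}\label{s:leaves}

We prove Proposition \ref{p:leaves} in four steps.

\medskip

{\bf Step 1: the map $E$.} Fix a closed annulus $S^{m-1}\times[-2,2]$ in $S^m$, with coordinates $(y,u)$, and a nonempty open set $P\subset S^m$ whose closure does not meet it. In this section $p_1,\dots,p_k$ denote the components of $p$.

In $\Omega:=\,]-2,2[\,\times B_2$, with coordinates $(u,p)$, join $a:=(-1,0)$ to $b:=(1,0)$ by an embedded arc. We take it in $\{p_1>0\}$ except for its endpoints, and parallel to the $p_1$-axis near them. For small $\rho\in\,]0,\frac12[$ a tubular neighborhood of the arc carries coordinates $\xi=(\xi_1,\dots,\xi_{k+1})$ ranging in
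\[
\cQ:=\{|\xi_3|<1+\rho,\ |\xi_i|<\rho\text{ for }i\neq3\}\,,
\]
such that $\cQ\cap\{p_1<\rho\}=\{|\xi_3|>1-\rho\}$ and
\begin{align*}
\xi&=(u+1,\ p_2,\ 1-p_1,\ p_3,\dots,p_k)&&\text{on }\{\xi_3>1-\rho\}\,,\\
\xi&=(p_2,\ u-1,\ p_1-1,\ p_3,\dots,p_k)&&\text{on }\{\xi_3<-1+\rho\}\,.
\end{align*}
Indeed both formulas preserve the orientation, so the two framings at the ends extend along the arc. This is where $k\geq2$ is used.

Choose a smooth $\delta:S^{m-1}\to[0,\frac12]$ with zero set $K$. Choose a smooth $\lambda:\cQ\to[0,1]$, compactly supported in $\{\xi_3>1-\rho\}$, which equals $1$ near $a$ and satisfies $\partial_{\xi_3}\lambda\leq0$ on $\{\xi_3\geq1\}$. Let $\lambda^*$ be its reflection in $\xi_3$. On $S^{m-1}\times\cQ$ we let $E$ fix $y$ and the $\xi_i$ with $i\neq3$, and act by
\[
\xi_3\ \mapsto\ \xi_3-\lambda(\xi)+(1-\delta(y))\,\lambda^*(\xi)\,.
\]
Elsewhere $E$ is the identity. Multiplying $\lambda$ and $\lambda^*$ by $t\in[0,1]$ gives the homotopy required in (a).

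Only leaves with $p_1<\rho$ are moved. Such a leaf meets $S^{m-1}\times\cQ$ in at most two pieces. Their images are a graph over $(y,\xi_1)$ on which $\xi_2$ is constant, and a graph over $(y,\xi_2)$ on which $\xi_1$ is constant. These meet in a null set, so (a) holds.

On $\{\xi_3\geq1\}$ the new coordinate $\xi_3$ is increasing in the old one, with derivative at least $1$. It is nonnegative, and it can vanish only where $p_1=0$. Likewise on $\{\xi_3\leq-1\}$ it is increasing and nonpositive, and it can vanish only where $p_1=0$ and $\delta(y)=0$. Hence $E$ is a local diffeomorphism at each point of $\{p_1\leq0\}$.

Set $X:=\sigma\cup\bar B_1(p_*)$ and $\Gamma_\pm:=S^{m-1}\times\{\pm1\}\subset S^m$. The only point of $X$ with $p_1\geq 0$ is the origin. It follows that the only pairs of points of $S^m\times X$ identified by $E$ are
\begin{equation}\label{e:double}
((y,-1),0)\quad\text{and}\quad((y,1),0)\,,\qquad y\in K\,.
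\end{equation}
Their common image is $(y,\xi=0)$. Near $\Gamma_-\times\{0\}$ and $\Gamma_+\times\{0\}$ the map $E$ is given respectively by
\begin{equation}\label{e:local}
\xi=(u+1,\,p_2,\,-p_1,\,p_3,\dots,p_k)\qquad\text{and}\qquad\xi=(p_2,\,u-1,\,p_1-\delta(y),\,p_3,\dots,p_k)\,.
\end{equation}

\medskip

{\bf Step 2: the metric near the crossing.} For small $|\xi_2|$ set
\[
\beta:=\xi_2\,\Delta\delta(y)\,,\qquad J:=\frac{1+|\nabla\delta(y)|^2}{1-\beta^2}\,,
\]
where $\nabla$ and $\Delta$ refer to the round metric of $S^{m-1}$, and define
\[
g_c:=g_{S^{m-1}}+d\xi_1^2+J\,d\xi_2^2+(d\xi_3+\beta J\,d\xi_2)^2+\sum_{i\geq4}d\xi_i^2\,.
\]
Consider the first family of leaves in \eqref{e:local}. The fibers of the projection onto $(y,\xi_1)$ are orthogonal to these leaves, and this projection preserves their volume.

The second family needs a computation. In the factor with coordinates $(y,\xi_2,\xi_3)$, the area element of a graph $\xi_3=f(y,\xi_2)$ is
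\[
\mathcal J=\sqrt{J(1+|\nabla_yf|^2)+(\partial_{\xi_2}f+\beta J)^2}\,.
\]
The graph is thus minimal if and only if
\[
{\rm div}_y\Big(\frac{J\,\nabla_yf}{\mathcal J}\Big)+\partial_{\xi_2}\Big(\frac{\partial_{\xi_2}f+\beta J}{\mathcal J}\Big)=0\,.
\]
For $f={\rm const}-\delta(y)$ we have $\mathcal J=J$, and the left hand side is $-\Delta\delta+\partial_{\xi_2}\beta=0$. These graphs therefore foliate the factor by minimal hypersurfaces, and the projection along their orthogonal trajectories preserves their volume. The remaining coordinates $\xi_1,\xi_4,\dots,\xi_{k+1}$ form a Euclidean factor. We obtain a map $\pi_+$ from a neighborhood of $\Gamma_+\times\{0\}$ to $S^m$, with $\pi_+(x,0)=x$, whose fibers are $E^*g_c$-orthogonal to the leaves and which preserves their volume.

At a point $(y,0)$ with $y\in K$ we have $\nabla\delta=0$ and $\beta=0$. The two sheets of $\iota_0$ have there the tangent planes $T_yS^{m-1}\oplus\R\,\partial_{\xi_1}$ and $T_yS^{m-1}\oplus\R\,\partial_{\xi_2}$, which meet orthogonally. Together with \eqref{e:double} this gives (b), for any metric conformal to $g_c$ near these points.

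\medskip

{\bf Step 3: an adapted metric.} Let $\omega'$ be a volume form on $S^m$ which agrees with that of $\iota_0^*g_c$ near $\Gamma_-\cup\Gamma_+$. Define $\pi:S^m\times B_8\to S^m$ by
\[
\pi(x,p):=\exp_x\big(\kappa_1(x)\kappa_2(p)\exp_x^{-1}\pi_+(x,p)\big)\,,
\]
where $\kappa_1$ and $\kappa_2$ are cutoff functions equal to $1$ near $\Gamma_+$ and $0$ respectively, and $\pi(x,p):=x$ where $\kappa_1\kappa_2=0$. We take $\kappa_1$ supported close to $\Gamma_+$. If then the support of $\kappa_2$ is small enough, each $\pi(\cdot,p)$ is $C^1$-close to the identity, and hence a diffeomorphism.

By Step 2, $E^*g_c$ satisfies the two conditions of adaptedness to $(\pi,\omega')$ near $(\Gamma_-\cup\Gamma_+)\times\{0\}$. Orthogonality of leaves and fibers is preserved by convex combinations of metrics. A partition of unity and a conformal change therefore give a metric $\gamma$ on $S^m\times B_8$ which is adapted to $(\pi,\omega')$ and equals $E^*g_c$ on a neighborhood $\cV$ of $(\Gamma_-\cup\Gamma_+)\times\{0\}$.

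By \eqref{e:double} and compactness, $X$ has an open neighborhood $U''\subset B_8$ with two properties: $E$ is a local diffeomorphism on $S^m\times U''$, and any two distinct points of this set with the same image lie in $\cV$. Thus $\gamma$ is the pullback of a metric on the open set $E(S^m\times U'')$. Fix open sets $X\subset U\Subset U'\Subset U''$ and a smooth metric $g'$ on $\bS$ which agrees with this one on $E(S^m\times U')$.

\medskip

{\bf Step 4: the areas.} The number $A:=\sup_p\mass_{g'}(\Sigma_p)$ is finite. Choose $h\in C^\infty_c(P)$, $h\geq 0$, so large that $\omega:=e^{mh}\omega'$ has integral $w\geq A$. Choose $\theta\in C^\infty_c(U')$ with values in $[0,1]$ and equal to $1$ on $U$, and set
\[
g_0:=e^{2\theta(p)h(x)}g'\,.
\]
On $P\times U'$ we have $E={\rm id}$ and $\pi(x,p)=x$. Hence $E^*g_0$ is adapted to $(\pi,\omega)$ on $S^m\times U$, which is (c). For $p\in U'$ we have $\mass_{g_0}(\Sigma_p)=\int e^{m\theta(p)h}\omega'\leq w$, while for $p\notin U'$ we have $\mass_{g_0}(\Sigma_p)\leq A$. This is (d).\qed

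\section{Barriers}\label{s:barriers}

We prove Proposition \ref{p:barrier}. All masses and distances in this section refer to $\hat g$. Part (b) follows from (a) by the compactness theorem for integral currents and the lower semicontinuity of mass. Since $I$ is compact, (a) is a consequence of the following claim.
\begin{itemize}
\item[(C)] If $p\in I$, $\cF(T_j-\Sigma_p)\to0$ and $\mass(T_j)\leq w$, then for large $j$ we have $T_j=\Sigma_{q_j}$ for some $q_j\in U$.
\end{itemize}

Since $\iota_p$ is an embedding, there is a ball $B\subset U$ centered at $p$ such that $E$ embeds $S^m\times B$ as an open set $N$ on which $\hat g=g_0$. On $N$ we have the calibration $\varphi$ corresponding to $\pi^*\omega$. Its value on any integral cycle with compact support in $N$ lies in $w\Z$.

Let $\varrho$ be the distance from $\supp\,\Sigma_p$, and fix $t_0>0$ with $\{\varrho\leq3t_0\}\subset N$. Set $\mu_j(t):=\|T_j\|(\{\varrho>t\})$. By lower semicontinuity the measures $\|T_j\|$ converge to $\|\Sigma_p\|$, so $\mu_j(t_0)\to0$. We show that, for large $j$,
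\begin{equation}\label{e:ode}
\mu_j(t)\leq C\,|\mu_j'(t)|^{\frac m{m-1}}\qquad\text{for a.e. }t\in\,]t_0,2t_0[\,,
\end{equation}
with $C$ independent of $j$.

Fix a small constant $\theta_0>0$. If $|\mu_j'(t)|>\theta_0$, then \eqref{e:ode} holds because $\mu_j\leq w$. Otherwise, for a.e.\ such $t$, the boundary of $T_j\res\{\varrho\leq t\}$ is an integral cycle of mass at most $|\mu_j'(t)|\leq\theta_0$. By the isoperimetric inequality \cite[4.2.10, 4.4.2]{Fed} it bounds an integral current $Z$, supported in $\{\varrho<3t_0\}$, with $\mass(Z)\leq C|\mu_j'(t)|^{m/(m-1)}$.

The cycle $T':=T_j\res\{\varrho\leq t\}-Z$ is supported in $N$. If $\theta_0$ is small and $j$ is large, then $T'(\varphi)>w/2$, and therefore $T'(\varphi)\geq w$. Hence
\[
w\leq\mass(T')\leq w-\mu_j(t)+\mass(Z)\,,
\]
which proves \eqref{e:ode}.

If $\mu_j(2t_0)>0$, then \eqref{e:ode} gives $(\mu_j^{1/m})'\leq-c<0$ a.e.\ on $]t_0,2t_0[$. As $\mu_j$ is monotone, $\mu_j(t_0)\geq(ct_0)^m$, which is impossible for large $j$. Thus $T_j$ is supported in $\{\varrho\leq2t_0\}$, and $T_j(\varphi)=w\geq\mass(T_j)$ for large $j$. So $T_j$ is calibrated by $\varphi$, and its tangent planes are tangent to the leaves. By Lemma \ref{l:tangent} it is an integer combination of leaves. Since $T_j(\varphi)=w=\mass(T_j)$, it is a single leaf.\qed

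\section{The initial degree}\label{s:degree}

We prove Proposition \ref{p:degree}. Recall that $\Sigma_p=S_p$ for $p\in B_1(p_*)$, and that these leaves have $g_0$-mass $w$.

\medskip

{\bf Step 1: a map of degree one.} Define $F:\bS\to\bS$ as follows. For $(x,p)\in S^m\times B_1(p_*)$ set
\[
F(x,p):=(x,Q(p))\,,\qquad Q(p):=10\sin\big(\tfrac\pi2|p-p_*|\big)\,\frac{p-p_*}{|p-p_*|}\,.
\]
Thus $F$ is a diffeomorphism of $S^m\times B_1(p_*)$ onto $S^m\times B_{10}$. At all other points set
\[
F:=\Big(0,\ 10\,\frac{\kappa(|\p|)\,\p-p_*}{|\kappa(|\p|)\,\p-p_*|}\Big)\in\R^{m+1}\times\R^k\,,
\]
where $\kappa:[0,10]\to[0,1]$ is smooth, vanishes on $[0,3]$ and equals $1$ on $[4,10]$. The map $F$ is Lipschitz and has degree one. It is therefore Lipschitz homotopic to the identity, and $F_\sharp\Phi$ is a sweepout whenever $\Phi$ is one.

Moreover, $\p\circ F$ is a Lipschitz function of $\p$ which is constant on $\{|\p|\leq3\}$. Hence its Lipschitz constant with respect to $g_R$ is at most $C/R$.

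\medskip

{\bf Step 2: cycles of mass at most about $w$.} Let
\[
\cX:=\{0\}\cup\{S_q:|q|<10\}\cup\{-S_q:|q|<10\}\subset\cZ\,.
\]
Assume that $R_j\to\infty$, $\limsup\mass_{g_{R_j}}(T_j)\leq w$ and $T_j\to T$. We claim that
\begin{equation}\label{e:limit}
F_\sharp T\in\cX\,,\qquad\text{and}\qquad F_\sharp T=\pm S_{Q(p)}\ \Longrightarrow\ T=\pm\Sigma_p\,.
\end{equation}
Indeed, by Step 1, $F_\sharp T$ annihilates every form $d\p_i\wedge\beta$. So $\p$ has zero differential on its tangent planes. Since $\p$ is an embedding on the sphere $\{|\p|=10\}$, the current $F_\sharp T$ has no mass there. By Lemma \ref{l:tangent}, on $S^m\times B_{10}$ it is a locally finite sum $\sum n_iS_{Q(q_i)}$ with integers $n_i$ and distinct $q_i$. Consequently the restriction of $T$ to $S^m\times B_1(p_*)$ is $\sum n_i\Sigma_{q_i}$. Since $\mass_{g_0}(T)\leq w$, we get $\sum|n_i|\leq1$. If the sum is $1$, then $T$ has no mass elsewhere. This proves \eqref{e:limit}.

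\medskip

{\bf Step 3: choice of the constants.} The set $\cX$ is homeomorphic to a wedge of two $k$-spheres. It is thus an absolute neighborhood retract, and there is a continuous retraction $\mathcal R:\mathcal N\to\cX$ from an open neighborhood $\mathcal N\subset\cZ$. After shrinking $\mathcal N$ we have $\cF(\mathcal R(T)-T)<\delta_0$ on $\mathcal N$, where $\delta_0$ is the constant of (A2). By continuity we can fix $\eps>0$ so small that:
\begin{itemize}
\item[(1)] if $|p-p_*|\leq\frac12$ and $\cF(T-\Sigma_p)<\eps$, then $|\tau(T)-p|<\frac14$ and $d(T)<r_0$;
\item[(2)] if $\cF(T\mp\Sigma_{p_*})<\eps$, then $F_\sharp T\in\mathcal N$ and $\mathcal R(F_\sharp T)=\pm S_{Q(p)}$ for some $p\in B_{1/2}(p_*)$.
\end{itemize}
We next choose $R$ large and $\eta_*$ small, so that each cycle with $\mass_{g_R}(T)\leq w+\eta_*$ satisfies:
\begin{itemize}
\item[(3)] $F_\sharp T\in\mathcal N$;
\item[(4)] if $\mathcal R(F_\sharp T)=\pm S_{Q(p)}$ with $|p-p_*|\leq\frac12$, then $\cF(T\mp\Sigma_p)<\eps$;
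\item[(5)] if $\tau(T)=p_*$ and $d(T)\leq r_0$, then $d(T)<\min\{\eps,r_0\}$.
\end{itemize}
Properties (3) and (4) follow by contradiction from \eqref{e:limit} and the compactness theorem. Property (5) follows from Proposition \ref{p:barrier}(b), because $g_R\geq g_0$.

\medskip

{\bf Step 4: conclusion.} Let $\sup\mass_{g_R}(\Phi)\leq w+\eta_*$. By (3) and (A2), the map $\Psi:=\mathcal R\circ F_\sharp\Phi:S^k\to\cX$ is homotopic in $\cZ$ to $F_\sharp\Phi$. It is therefore not null-homotopic. Since $k\geq2$, $\Psi$ has nonzero degree onto one of the two spheres of $\cX$. Assume that this is the sphere of the cycles $+S_q$. In the other case the same argument, with the lower signs in (2) and (4), gives the conclusion for $-\Phi$.

Let $O$ be the open set of those $z$ for which $\Psi(z)=S_{Q(p)}$ with $p\in B_{1/2}(p_*)$. Writing $G(z):=p$ we obtain a continuous map $G:\bar O\to\bar B_{1/2}(p_*)$, with $|G-p_*|=\frac12$ on $\partial O$ and $\deg(G,O,p_*)\neq0$. By (4) and (1),
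\[
|\tau\circ\Phi-G|<\tfrac14\qquad\text{and}\qquad d\circ\Phi<r_0\qquad\text{on }\bar O\,.
\]
Hence $\deg(\tau\circ\Phi,O,p_*)\neq0$. By (5), $\deg(\Phi,p_*,r_0)$ is defined. By (5) and (2), every $z$ with $\tau(\Phi(z))=p_*$ and $d(\Phi(z))\leq r_0$ lies in $O$. Excision gives $\deg(\Phi,p_*,r_0)=\deg(\tau\circ\Phi,O,p_*)\neq0$.\qed

\section{Other minimal submanifolds with the same area}\label{s:sard}

It remains to choose $s$ in \eqref{e:metric} so that Theorem \ref{t:main}(iv) holds.

\begin{lemma}\label{l:sard}
For a.e.\ $s\in\,]0,1[$, every $g^s$-minimal immersion of a closed $m$-manifold with area $w$ takes values in $\supp\,\Sigma_0$. If $m=2$, the same holds for branched minimal immersions of closed Riemann surfaces.
\end{lemma}

\begin{proof}
There are countably many closed $m$-manifolds $M$ up to diffeomorphism. For each of them, the pairs $(s,f)$ with $f:M\to\bS$ smooth form a separable metric space. It thus suffices to consider one pair $(s_0,f_0)$ which violates the conclusion, and to show that the violating pairs near it have their first component in a null set.

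Up to reparametrization, the immersions near $f_0$ are normal graphs over $f_0$. The Jacobi operator of $f_0$ is elliptic and self-adjoint, so the Lyapunov--Schmidt reduction applies. It gives a smooth family of immersions $f_{s,v}$, with $s$ near $s_0$ and $v$ near $0$ in the finite dimensional kernel of this operator, and $f_{s_0,0}=f_0$. If $\mathcal A(s,v)$ denotes the $g^s$-area of $f_{s,v}$, the $g^s$-minimal immersions near $f_0$ are the $f_{s,v}$ with $\partial_v\mathcal A(s,v)=0$. Since $f_0$ is minimal and is not contained in $\{\psi=0\}$,
\[
\partial_s\mathcal A(s_0,0)=-\frac m2\int_M\psi\circ f_0<0\,.
\]
Near $(s_0,0)$ the set $\{\mathcal A=w\}$ is therefore the graph of a smooth function $s=\phi(v)$. On it, $\partial_v\mathcal A=0$ if and only if $D\phi=0$. The values of $s$ in question are thus critical values of $\phi$, and they form a null set by Sard's theorem.

For branched immersions we use the Dirichlet energy in place of the area. We regard it as a function of $s$, of the map, and of a conformal structure $c$ ranging in a local slice of Teichm\"uller space. A branched minimal immersion is critical with respect to both the map and $c$, and its energy is its area. The linearized harmonic map equation is elliptic and self-adjoint. The reduction in the map variable gives a smooth function $\mathcal A(s,v,c)$, and the argument above applies with $(v,c)$ in place of $v$.
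\end{proof}

Fix $s$ as in Lemma \ref{l:sard}, and let $f:M\to\supp\,\Sigma_0$ be an immersion with area $w$. Near a double point, $\supp\,\Sigma_0$ consists of two smooth sheets with different tangent planes, which meet in a nowhere dense subset of each. By continuity of its tangent plane, $f$ lies locally in one of them. Hence $f=\iota\circ\tilde f$ for a covering map $\tilde f:M\to S^m$. The area of $f$ is $w$ times the number of sheets of $\tilde f$, so $\tilde f$ is a diffeomorphism.

If $m=2$ and $f$ is a branched minimal immersion, the same argument applies away from the branch points. Since a punctured disk is connected, the lift $\tilde f$ extends across them as a weakly conformal map. It is then a branched covering with one sheet, hence a diffeomorphism. This proves (iv) and completes the proof of Theorem \ref{t:main}.\qed

\appendix

\section{Cycles tangent to the leaves}

\begin{lemma}\label{l:tangent}
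Let $B\subset\R^k$ be open, and let $T$ be a locally integral $m$-current without boundary in $S^m\times B$. Assume that the tangent planes of $T$ are tangent to the leaves $\|T\|$-almost everywhere. Then $T=\sum_in_i\cur{S^m\times\{q_i\}}$, with $n_i\in\Z$ and $\{q_i\}$ locally finite in $B$.
\end{lemma}

\begin{proof}
Let $\omega$ be a volume form on $S^m$ with $\int\omega=1$, pulled back to $S^m\times B$. By assumption $T$ annihilates all forms $dp_i\wedge\beta$. Hence $T\res h(p)$ is a cycle for every $h\in C^\infty_c(B)$. By bounded convergence, $T_A:=T\res(S^m\times A)$ is a cycle for every Borel set $A\Subset B$, and it is integer rectifiable. Its projection to $S^m$ is an integer multiple of $\cur{S^m}$, so that $\nu(A):=T_A(\omega)$ is an integer.

A locally finite signed measure with integer values has the form $\nu=\sum n_i\delta_{q_i}$, with $n_i\in\Z$ and $\{q_i\}$ locally finite. For $f\in C^\infty(S^m)$, the form $f\omega-(\int f\omega)\,\omega$ is exact. Therefore
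\[
T\big(h(p)f(x)\,\omega\big)=\Big(\int f\omega\Big)\int h\,d\nu\,.
\]
These forms, together with the forms $dp_i\wedge\beta$, span a dense subspace of the test forms. The lemma follows.
\end{proof}

\end{document}
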